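\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\bbP}{\mathbb P}
\newcommand{\bbE}{\mathbb E}
\newcommand{\CR}{\mathrm{CR}}
\newcommand{\SLE}{\mathrm{SLE}}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
\newcommand{\sH}{\mathsf H}
\newcommand{\sm}{\mathsf m}
\newcommand{\wh}{\widehat}

\title{Backbone exponents with defects for two-dimensional percolation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For critical site percolation on the triangular lattice, let $T_k(n)$ be the least number of white sites on $k$ disjoint paths from the origin to distance $n$. The backbone exponent of Nolin, Qian, Sun and Zhuang governs the event $T_2(n)=0$. We determine the decay exponent of $\bbE[s^{T_1(n)}t^{T_2(n)}]$ for all $s,t\in[0,1]$. It is a root of an explicit series in general, and of an elementary function when $s=0$. This yields the exponent for two disjoint arms with at most $\rho\log n$ white sites, for every $\rho\ge0$. It also shows that $T_2(n)/T_1(n)\to18/5$ almost surely. The proof combines a renewal structure at the pivotal sites of geodesics with conformal welding in Liouville quantum gravity.
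\end{abstract}

\section{Introduction}

Critical site percolation on the triangular lattice has a conformally invariant scaling limit \cite{Sm01}, whose interfaces are $\SLE_6$ curves. This soon led to the one-arm exponent $5/48$ \cite{LSW02} and to the polychromatic arm exponents \cite{SW01}. Several arms of one color proved much harder. The exponent for two disjoint black arms, called the backbone exponent, was computed by Nolin, Qian, Sun and Zhuang \cite{NQSZ}.

Here we allow the two arms to use white sites, which we call defects. A bounded number of defects changes arm probabilities only by logarithmic factors \cite{No08}. When the number of defects is of order $\log n$, a continuous family of exponents appears. We compute this whole family. The backbone exponent is one of its endpoints.

The derivation has two parts. We first express the exponents through the step law of a renewal process. We then compute this law using Liouville quantum gravity (LQG).

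\subsection{Main results on arms with defects}

Color the sites of the triangular lattice black or white, independently and with probability $1/2$ each. Let $B_n$ be the set of sites within distance $n$ of $0$, and let $A_{m,n}=B_n\setminus B_m$. An \emph{arm} of $A_{m,n}$ is a path in $A_{m,n}$, of any colors, from a neighbor of $B_m$ to a neighbor of the complement of $B_n$. Let $T_k(m,n)$ be the least number of white sites on $k$ disjoint arms, and set $T_k(n)=T_k(0,n)$. Put
\[
\zeta(\theta)=\frac{4\theta^2-1}{12},\qquad \cD(\theta)=\theta+\frac2{\sqrt3}\sin\frac{4\pi\theta}3 .
\]
The function $\cD$ is positive on $(0,\frac34]$ and convex on $[\frac34,\frac54]$. Its zeros in $(0,\frac54]$ are $1$ and a number $\theta_*\approx1.149$. The main theorem of \cite{NQSZ} reads
\begin{equation}\label{eq:backbone}
\bbP(T_2(n)=0)=n^{-\xi+o(1)},\qquad \xi=\zeta(\theta_*)=0.35666\ldots
\end{equation}
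Our first result interpolates between the one-arm exponent and $\xi$.

\begin{theorem}\label{thm:closed}
For $t\in(0,1]$ we have $\bbE[t^{T_2(n)};\,T_1(n)=0]=n^{-\zeta(\theta)+o(1)}$, where $\theta$ is the unique solution in $[\frac34,\theta_*)$ of
\begin{equation}\label{eq:closed}
1-\frac{\sqrt3\cos(2\pi\theta/3)}{\sin 2\pi\theta}\Big(\cD(\theta)-\frac{9\sin^2\pi\theta}{4\cD(\theta)}\Big)=\frac1t .
\end{equation}
\end{theorem}

The general statement needs an integral operator. Set
\[
\varphi=\frac{2\pi\theta}3,\quad q=2\cos\varphi,\quad p=q+\frac2{\sqrt3}\sin\varphi,\quad c_0=\frac{3\sqrt3}{4\pi},\quad \varrho(u)=\frac{1-u}{1-u^{3/2}},
\]
and define, for $r>0$,
\begin{align*}
\sH f(r)&=c_0\int_0^\infty\frac{\varrho(u)^2u^{1-\theta}}{1+(ru)^{3/2}}\,f(u)\,du,
\qquad g_e(r)=\frac{r^\theta-1-\theta r^{\theta-1}(r-1)}{(r-1)^2},\\
g(r)&=\frac{\theta}{(1-q)(1+r^{3/2})}\Big(\frac{r^{\theta-1}\big((1+q)r^{3/2}+q-1\big)-2q}{r-1}-p\Big).
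\end{align*}
Let $f_k=\sH^k(g-g_e)$. For $\theta\in(\frac14,\frac12)$ and $k\ge1$, let $a_k=\lim_{r\to\infty}r^{3/2}f_k(r)$ and $g_*=\theta p/(q-1)$. For $z\in[0,1]$ put
\begin{equation}\label{eq:K}
K_z(\theta)=\frac{g_*-(q-z)\sum_{m\ge1}z^{m-1}a_{2m}}{g_*+(q-z)\sum_{m\ge1}z^{m-1}a_{2m-1}} .
\end{equation}
The series converge geometrically. Formula \eqref{eq:ak} below continues the $a_k$, and hence $K_z$, meromorphically to $\frac14<\operatorname{Re}\theta<\frac54$. We use the convention $0^0=1$.

\begin{theorem}\label{thm:main}
For all $s,t\in[0,1]$,
\[
\bbE\big[s^{T_1(n)}t^{T_2(n)}\big]=n^{-\xi(s,t)+o(1)} .
\]
For $t>0$ we have $\xi(s,t)=\zeta(\theta)$, where $\theta$ is the smallest solution in $[\frac12,\frac54)$ of $tK_{st^2}(\theta)=1$. Moreover, $\xi(s,0)=\lim_{t\downarrow0}\xi(s,t)=\xi$.
\end{theorem}

This contains \eqref{eq:backbone}, which is not used in the proof. Yao \cite{Yao} showed that $T_1(n)/\log n\to1/(2\sqrt3\pi)$ almost surely. For two paths we obtain the following.

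\begin{theorem}\label{thm:ld}
Almost surely,
\[
\frac{T_2(n)}{\log n}\to\mu:=\frac{3\sqrt3}{5\pi},\qquad\text{and hence}\qquad \frac{T_2(n)}{T_1(n)}\to\frac{18}5 .
\]
For every $\rho\ge0$,
\[
\bbP(T_2(n)\le\rho\log n)=n^{-\mathcal I(\rho)+o(1)},\qquad \mathcal I(\rho)=\sup_{\beta\ge0}\big(\xi(1,e^{-\beta})-\rho\beta\big).
\]
We have $\mathcal I(0)=\xi$, and $\mathcal I(\rho)=0$ exactly when $\rho\ge\mu$.
\end{theorem}

\subsection{The exponents in terms of a renewal measure}

Two disjoint paths cost $2T_1$ unless some site lies on all the cheapest single paths. At the first such site the pair pays one extra unit, and the problem restarts in a smaller domain. Let $S$ be the decrease in log conformal radius during one such step, and let $j$ be the number of white circuits crossed. In Section~\ref{sec:renewal} we show that $(S,j)$ has a limit law $\sm$, a measure of mass at most one on $[0,\infty)\times\{0,1,\dots\}$. Write $M_z(\zeta)=\sm[z^je^{\zeta S}]$.

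\begin{theorem}\label{thm:renewal}
For $s\in[0,1]$ and $t\in(0,1]$, the exponent $\xi(s,t)$ exists and is the unique solution of $tM_{st^2}(\zeta)=1$.
\end{theorem}

\begin{theorem}\label{thm:moment}
For $z\in[0,1]$, the function $K_z$ has a first pole $\theta_z$ in $(\frac14,\frac54)$, and $\frac12<\theta_z\le\theta_*=\theta_0$. On $(\frac14,\theta_z)$ we have $M_z(\zeta(\theta))=K_z(\theta)$. The function $K_0$ is the left side of \eqref{eq:closed}.
\end{theorem}

In particular, $K_z$ is strictly increasing on $[\frac12,\theta_z)$, starts from a value at most $1$, and tends to $\infty$. Since $K_0(\frac34)=1$, these two theorems imply Theorem~\ref{thm:closed} and the case $t>0$ of Theorem~\ref{thm:main}.

We do not compute $\sm$ directly. Instead we take a typical point on the $m$th white circuit and decompose at the first pivotal site for that point. This writes the Laplace transform of $\sm$ as a ratio of two first moments. Both involve only iterates of one chordal exploration, which LQG turns into the operator $\sH$.

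\subsection{Outlook and perspectives}

\subsubsection{Related work}
\begin{itemize}
\item Formula \eqref{eq:backbone} was rederived by SLE martingales in \cite{MW}, and refined to an annulus crossing formula in \cite{SXZ}. Cai \cite{Cai} characterized the monochromatic three-arm exponent by an explicit operator, and sketched the case of more arms. His proof also leads to an integral equation for functions of two quantum boundary lengths. These works concern arms without defects.
\item The exploration of successive white circuits is classical, and is used for $T_1$ in \cite{Yao}. The idea of obtaining the backbone exponent from a renewal process for conformal radii is from \cite{NQSZ}. The method of Section~\ref{sec:welding}, which combines conformal welding with a change of insertion, is due to Ang, Holden and Sun \cite{AHS24}, and we use it in the form given in \cite{NQSZ}. The coupling in the appendix follows \cite{Ke86,GPS}.
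\end{itemize}

\subsubsection{Open questions}
\begin{itemize}
\item We do not treat $T_k$ for $k\ge3$, where the renewal state would carry $k-1$ marked points. Is the limit of $T_k(n)/T_1(n)$ always rational?
\item We have no closed form for $K_z$ when $z>0$, and we do not study the upper tail of $T_2$.
\end{itemize}

\section{Defects and the renewal measure}\label{sec:renewal}

\subsection{Preliminaries on Bernoulli percolation}

Sites are identified with hexagons, and the origin is regarded as black. We use the Harris and BK inequalities and the Russo--Seymour--Welsh (RSW) estimates freely.

A \emph{connector} at radius $m$ consists of four circuits in disjoint fixed subannuli, two in $A_{0.8m,m}$ and two in $A_{m,1.2m}$, together with two arms of $A_{0.8m,1.2m}$ in opposite half-planes. Let $Y(m)$ be the least number of white sites on a connector. By RSW, duality and BK, for large $m$ the variable $Y(m)$ vanishes with probability at least $c$ and has uniformly exponential tails. The same tail bound holds for $T_2(m,Lm)$ with $L$ fixed. As in \cite[Appendix A]{NQSZ}, Menger's theorem gives, for $k=1,2$ and $2l\le m\le n/2$,
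\begin{equation}\label{eq:glue}
0\le T_k(l,n)-T_k(l,m)-T_k(m,n)\le Y(m).
\end{equation}

A \emph{domain} is a finite connected set $D\ni0$ such that each site of its outer boundary $\partial D$ has a neighbor in the infinite component of the complement of $D\cup\partial D$. The hexagons of $D$ form a Jordan domain, and each site of $\partial D$ occupies one arc of its boundary. We write $\CR(D)$ and $\omega_D$ for the conformal radius and harmonic measure seen from $0$. We write $\psi_D$ for a conformal map onto the unit disk $\mathbb D$ fixing $0$.

A \emph{$D$-path} starts on $\partial D$ and then stays in $D$. Its cost is the number of white sites of $D$ on it. For an arc $I\subset\partial D$, let $d_I(y)$ be the least cost of a $D$-path from $I$ to $y$, and let $d=d_{\partial D}$. A \emph{geodesic} to $y$ is a simple $D$-path to $y$ of cost $d(y)$. Let $T_1(D)=d(0)$, and let $T_2(D)$ be the least total cost of two $D$-paths to $0$ that share only $0$.

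A \emph{state} is a pair $X=(D,I)$. We write $(D,x)$ when $I=\{x\}$. Set
\[
\cG(X)=\{d_I(0)=d(0)\},\qquad \Phi(X)=\bbP(\cG(X)).
\]

\subsection{The first pivotal site}

Let $v\in D\cup\partial D$ with $v\neq0$, and put $j=d(v)$. Let $\cB_v$ be the set of endpoints of $D$-paths that avoid $v$ and cost at most $j$. If $0\notin\cB_v$, remove $\cB_v$ and its neighbors from $D$, and let $D[v]$ be the component of $0$. This is a domain. Each site of $\partial D[v]\setminus\{v\}$ is white, has $d=j+1$, and is the end of a geodesic avoiding $v$.

Call $v$ \emph{exposed} if $0\notin\cB_v$ and $v\in\partial D[v]$. Call $v$ \emph{primary} if no other site lies on all geodesics to $v$. Suppose that $v$ is exposed, and use primes for distances in $D'=D[v]$. Splitting paths at their last visit to $\partial D'$ gives, for $y\in D'$,
\begin{equation}\label{eq:inside}
\begin{gathered}
d(y)=j+\min\{d'_v(y),\,1+d'(y)\},\\
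\text{all geodesics to $y$ contain $v$}\iff d'_v(y)=d'(y).
\end{gathered}
\end{equation}
Also, since at most one of two disjoint paths contains $v$,
\begin{equation}\label{eq:lower}
\text{two disjoint $D$-paths to $\partial D'$ have total cost at least $2j+1$.}
\end{equation}

A site $v\ne0$ is \emph{pivotal} if it lies on all geodesics to $0$. Geodesics visit the pivotal sites in a common order, and the first one is the only primary one. A pivotal site $v$ is exposed. Indeed, if $0\in\cB_v$ or $v\notin\partial D[v]$, then some geodesic to $0$ avoids $v$.

\begin{lemma}\label{lem:step}
Let $v$ be primary and exposed, with $j=d(v)$ and $D'=D[v]$. Then $v$ is the first pivotal site if and only if $\cG(D',v)$ holds. In that case $\cG(D,I)$ is equivalent to $d_I(v)=j$, and
\[
T_1(D)=j+T_1(D'),\qquad T_2(D)=2j+1+T_2(D').
\]
\end{lemma}

\begin{proof}
Everything except the bound $T_2(D)\le2j+1+T_2(D')$ follows from \eqref{eq:inside} and \eqref{eq:lower}.

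View $T_2(D')$ as a minimum-cost flow problem with unit vertex capacities and a source joined to $\partial D'$. A geodesic from $v$ is an optimal flow of value one. An optimal flow of value two is obtained from it by augmenting along a shortest residual path \cite{Su74}, and this path does not return to the source. So some optimal pair in $D'$ starts from $v$ and from another site $y\in\partial D'$.

It remains to find disjoint geodesics of $D$ to $v$ and $y$ that stay outside $D'$. Consider the directed graph on $\cB_v\cup\{v,y\}$ formed by the steps of geodesics that start from a site of $\cB_v$. Directed paths from $\partial D$ in this graph are geodesics. A single site separating $\partial D$ from $\{v,y\}$ would lie on all geodesics to $v$, so it would be $v$. But $y$ can be reached without $v$. Menger's theorem now gives the two geodesics.
\end{proof}

For $X=(D,I)$ and $X'=(D',v)$, define
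\[
Q_j(X,X')=\bbP\big(v\text{ is primary and exposed},\ D[v]=D',\ d_I(v)=d(v)=j\big).
\]
This event does not depend on the colors in $D'$. Start from $X$ under $\bbP(\,\cdot\mid\cG(X))$, and pass repeatedly to the state given by the first pivotal site, stopping if there is none. By Lemma~\ref{lem:step}, this is a Markov chain with strictly decreasing domains and transition probabilities
\[
\bar Q_j(X,X')=Q_j(X,X')\,\Phi(X')/\Phi(X).
\]
For such a step we set $S=\log(\CR(D)/\CR(D'))$.

\subsection{Half-steps and their scaling limit}

Given $(D,I)$, set $d^*=\min\{d_I,\frac12+d_{\partial D\setminus I}\}$, so that $\cG(D,I)=\{d^*(0)\in\mathbb Z\}$. Remove $\{d^*\le\frac{k-1}2\}$ and its neighbors from $D$, and let $D^k$ be the component of $0$. If $0$ is removed, then $D^k$ contributes zero to the expectations below. On $\partial D^k$ the function $d^*$ takes values in $\{\frac k2,\frac{k+1}2\}$. Let $I^k$ be the part where it equals $\frac k2$, and let $J^k$ be the part where it is an integer.

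Thus $D^1$ is obtained by removing the black cluster $\cK$ of $I$ and its neighbors, and $I^1=\partial D^1\cap\partial D$. By planarity $I^1$ is an arc, possibly empty. We call $(D,I)\mapsto(D^1,I^1)$ a \emph{half-step}. Iterating it produces $(D^k,I^k)$, and $D^k$ is determined by the colors outside it. The domain $D^{2m}$ does not depend on $I$. Its boundary is the $m$th white circuit, on which $d=m$.

We use convergence to $\SLE_6$ in the following form. If $\CR(D)\to\infty$ and $\omega_D(I)\to\vartheta\in(0,1)$, then the image under $\psi_D$ of the interface between black $I$ and white $\partial D\setminus I$ converges in law to chordal $\SLE_6$, uniformly up to rotation and reparametrization. See \cite{Sm01,CN07}, and \cite{BCL,KS17,KhS} for general domains. These references assume that the rescaled domains are bounded. The Beurling and RSW estimates remove this assumption, after moving the marked points by a small harmonic distance and cutting off the far part of $D$.

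\begin{lemma}\label{lem:half}
If $\CR(D)\to\infty$ and $\omega_D(I)\to\vartheta\in[0,1]$, then
\[
\big(\CR(D^1)/\CR(D),\ \omega_{D^1}(I^1)\big)\to(\mathsf r,\vartheta')
\]
in law, jointly with the inradius of $\psi_D(D^1)$. The limit depends only on $\vartheta$.

For $\vartheta\in(0,1)$, let $\eta$ be the outer boundary of the $\SLE_6$ on its white side. Then $\vartheta'>0$ exactly when $0$ lies in a component between $\eta$ and the white arc. In that case $\mathsf r$ is the conformal radius of this component, and $\vartheta'$ is the harmonic measure of its boundary arc on $\partial\mathbb D$.
\end{lemma}

\begin{proof}
Let $\vartheta\in(0,1)$. Uniform convergence of the interface gives Carath\'eodory convergence of the complementary component of $0$. It also gives convergence of the side on which $0$ lies, which is a winding number, and of the harmonic measure of $\partial\mathbb D$ in that component, by the Beurling estimate. The hexagons along the interface may be removed as well, since their images are uniformly small.

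If $0$ is on the white side, this component is $D^1$. Otherwise $I^1$ is empty, and it remains to perform a half-step from the whole boundary of the component. A half-step from a whole boundary is the composition of two half-steps started from an arc of harmonic measure $1/2$, so we can repeat the argument. Each repetition reduces the conformal radius by a definite factor, and $\CR(D)/\CR(D^1)$ is tight by RSW. Hence the number of repetitions is tight.

For $\vartheta\in\{0,1\}$, the crossing bound (C2) of the appendix shows that the limit is the same as for $I=\emptyset$ or $I=\partial D$.
\end{proof}

For $\theta\in(\frac14,\frac12]$ put $\lambda=-\zeta(\theta)\ge0$, and define
\[
\cH f(\vartheta)=\bbE_\vartheta[\mathsf r^\lambda f(\vartheta')],\qquad \cH_0f(\vartheta)=\bbE_\vartheta[\mathsf r^\lambda f(\vartheta');\,\vartheta'>0].
\]
Lemma~\ref{lem:half} holds along arbitrary sequences. So $\cH$ preserves continuity, and iterated half-steps converge as well.

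The first white circuit corresponds to the outermost $\mathrm{CLE}_6$ loop around $0$ \cite{CN06}. The $\lambda$th moment of its conformal radius is $1/q$ \cite{SSW}. Therefore
\begin{equation}\label{eq:ends}
\cH f(0)=f(1),\qquad \cH f(1)=f(0)/q,\qquad \cH^21=1/q .
\end{equation}
Let $e(\vartheta)=\vartheta$. Define $F_k=\cH^ke$ for even $k$, and $F_k=\cH^k(1-e)$ for odd $k$.

\subsection{A first-moment identity}

We need a substitute for harmonic measure that can be compared with percolation probabilities down to the lattice scale. Let $O_D=\psi_D^{-1}(\frac12\mathbb D)$, and write $\leftrightarrow$ for connection by a black path in $D$. The next two statements are proved in the appendix.

\begin{lemma}\label{lem:w}
There are measures $w_D$ on $\partial D$, of mass at most one, and a constant $c_*>0$ such that:
\begin{enumerate}
\item[(a)] $\sup_I|w_D(I)-c_*\omega_D(I)|\to0$ as $\CR(D)\to\infty$, where $I$ ranges over arcs;
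\item[(b)] $w_D(I)\le C\omega_D(I)^c\,\bbP(I\leftrightarrow O_D)$ for every domain $D$ and every arc $I$.
\end{enumerate}
\end{lemma}

With $D^0=D$ and $J^0=I$, set
\[
W_k(X)=\bbE\big[\CR(D^k)^\lambda\,w_{D^k}(J^k)\big],\qquad R_k(X)=\frac{W_k(X)}{\Phi(X)\CR(D)^\lambda}.
\]

\begin{proposition}\label{prop:ratio}
For each $k$, the ratio $R_k(D,x)$ is bounded over all $(D,x)$. As $\CR(D)\to\infty$, it converges uniformly to a constant $U_k$. We have $U_0=0$, $U_1>0$, and $U_k/U_1=\lim_{\vartheta\downarrow0}F_k(\vartheta)/F_1(\vartheta)$ for $k\ge1$.
\end{proposition}

\begin{lemma}\label{lem:identity}
For every state $X$ and every $m\ge1$,
\[
0\le W_{2m}(X)-\sum_{j<m}\sum_{X'}Q_j(X,X')\,W_{2(m-j)-1}(X')\le\sum_{X'}Q_{m-1}(X,X')\,W_0(X').
\]
\end{lemma}

\begin{proof}
The quantity $W_{2m}(X)$ is the expected sum of $\CR(D^{2m})^\lambda w_{D^{2m}}(y)$ over the sites $y\in\partial D^{2m}$ with $d_I(y)=d(y)$. We sort these sites by the first site $v$ common to all geodesics to $y$. This $v$ is primary, and $d_I(y)=d(y)$ is equivalent to $d_I(v)=d(v)$.

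Suppose that $v\ne y$. Since $y$ is white, $j=d(v)<m$, and so $D^{2m}\subset D[v]$. No geodesic to $y$ avoids $v$. Hence $y\in D[v]$ and $v$ is exposed.

Conversely, fix a primary exposed site $v$ with $d_I(v)=d(v)=j<m$. By \eqref{eq:inside}, $D^{2m}$ is the domain obtained after $2(m-j)-1$ half-steps from $(D[v],v)$. Again by \eqref{eq:inside}, the sites of $\partial D^{2m}$ all of whose geodesics contain $v$ form the set $J^{2(m-j)-1}$ of that state. The colors in $D[v]$ are independent of the event defining $Q_j$. So the terms with $v\neq y$ give exactly the double sum.

Suppose that $v=y$, and turn $y$ black. Then $y$ is still primary, it is exposed with $D[y]$ equal to the former $D^{2m}$, and $d_I(y)=d(y)=m-1$. For fixed $y$ this map is injective and preserves probability. This gives the upper bound.
\end{proof}

\begin{proposition}\label{prop:m}
As $\CR(D)\to\infty$, uniformly in $(D,x)$, the law of the first step $(S,j)$ from $(D,x)$ converges vaguely to a measure $\sm$. For $\lambda>0$ and $m\ge1$,
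\begin{equation}\label{eq:conv}
U_{2m}=\sum_{i<m}\sm[e^{-\lambda S};\,j=i]\;U_{2(m-i)-1}.
\end{equation}
\end{proposition}

\begin{proof}
Divide Lemma~\ref{lem:identity} by $\Phi(X)\CR(D)^\lambda$. Each term $Q_j(X,X')W_k(X')$ becomes $\bar Q_j(X,X')e^{-\lambda S}R_k(X')$. Large values of $S$ are negligible because $R_k$ is bounded. For bounded $S$ we have $R_k(X')\to U_k$. Since $U_0=0$, every subsequential limit satisfies \eqref{eq:conv}. Since $U_1>0$, these equations determine the Laplace transforms recursively for an interval of values of $\lambda$. So the limit is unique.
\end{proof}

\subsection{Derivation of the discrete exponents}

In this subsection we assume Theorem~\ref{thm:moment}, which is proved in the next two sections from Propositions~\ref{prop:ratio} and~\ref{prop:m}. Write $Z(m,n)=\bbE[s^{T_1(m,n)}t^{T_2(m,n)}]$ and $z=st^2$.

\begin{proof}[Proof of Theorem~\ref{thm:renewal}]
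Let $\zeta_0\ge0$ be the solution of $tM_z(\zeta_0)=1$.

\emph{Lower bound.} Fix $\zeta>\zeta_0$, and let $Z(X)=\bbE[s^{T_1(D)}t^{T_2(D)}\mid\cG(X)]$. Lemma~\ref{lem:step} gives
\begin{equation}\label{eq:rec}
Z(X)\ge t\sum_{j,X'}z^j\,\bar Q_j(X,X')\,Z(X').
\end{equation}
Since $tM_z(\zeta)>1$, Proposition~\ref{prop:m} provides $r_0$ such that $t\sum z^j\bar Q_j(X,X')e^{\zeta S}\ge1$ for all $X=(D,x)$ with $\CR(D)\ge r_0$.

If $\CR(D)<r_0$, require that $x\leftrightarrow0$ and that $B_{r_0+3}$ is black. Then $\cG(D,x)$ holds and $T_2(D)=0$. By (C1) and \eqref{eq:phi} in the appendix, this event has probability at least $c(r_0)\Phi(D,x)$. Induction on $|D|$ now gives $Z(D,x)\ge c\,\CR(D)^{-\zeta}$ for all $(D,x)$.

Finally take $X=(B_n,\partial B_n)$, for which $\Phi(X)=1$. Lemma~\ref{lem:identity} with $m=1$ and $\lambda=0$ shows that $c\le W_2(X)\le C\sum_{X'}\bar Q_0(X,X')$. By \eqref{eq:rec}, $Z(0,n)\ge Z(X)\ge cn^{-\zeta}$.

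\emph{Upper bound.} Fix $\zeta<\zeta_0$. By \eqref{eq:glue} and independence, $Z$ is submultiplicative. It therefore suffices to prove, with $C$ independent of the large number $L$, that
\begin{equation}\label{eq:ann}
\limsup_{m\to\infty}Z(m,Lm)\le CL^{-\zeta}.
\end{equation}
Let $D=B_{2Lm}$, $x\in\partial D$ and $V=s^{T_1(m,Lm)}t^{T_2(m,Lm)}$. For constants $L_0$ and $C_0$, let $\mathcal E$ be the intersection of the following events.
\begin{enumerate}
\item[(i)] $Y(Lm)=0$, $x\leftrightarrow B_{Lm}$, and two disjoint black $D$-paths reach $B_{Lm}$.
\item[(ii)] $Y(m)=Y(m/L_0)=0$.
\item[(iii)] $T_1(m/L_0,m)=0$ and $1\le T_2(m/L_0,m)\le C_0$.
\end{enumerate}
Put $P_1=\bbP(T_1(m/L_0,m)=0)$. The variable $V\mathbf 1_{\text{(i)}}$ is increasing in the black sites and does not depend on $B_m$. The Harris and BK inequalities give
\[
\bbE[V;\mathcal E]\ge\bbE[V;\text{(i)}]\,\big(cP_1-P_1^2-\bbP(T_2(m/L_0,m)>C_0)\big),
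\]
where $c$ does not depend on $L_0$. Choose $L_0$ and then $C_0$ so that the last factor is bounded below. By Harris, RSW and \eqref{eq:phi}, we get $\bbE[V;\mathcal E]\ge cZ(m,Lm)\Phi(D,x)$. Note that $\mathcal E\subset\cG(D,x)$.

Work on $\mathcal E$. Let $\gamma_1$ be a black circuit of the connector just outside $B_m$, and let $\gamma_2$ be one just inside $B_{m/L_0}$. Let $D=D_0,D_1,\dots$ be the domains of the Markov chain, with increments $j_1,j_2,\dots$

By (iii) and Menger's theorem, some site $v_0$ lies on all black arms of $A_{m/L_0,m}$. If $\gamma_1\subset D_i$, then every geodesic to $0$ in $D_i$ goes from $\gamma_1$ to $\gamma_2$ at zero cost. So $v_0$ is pivotal for $D_i$, and the chain continues. The first pivotal site $v$ precedes $\gamma_2$. The set $\cB_v$ cannot meet $\gamma_2$, since this would give a geodesic avoiding $v$. Hence $\gamma_2\subset D_{i+1}$.

There is therefore an index $N$ with $\gamma_2\subset D_N$ and $\gamma_1\not\subset D_N$. By Koebe's theorem, $cm\le\CR(D_N)\le Cm$. The connectors provide one $D$-path to $\gamma_2$ of cost at most $T_1(m,Lm)$. They also provide two disjoint ones of total cost at most $T_2(m,Lm)+C_0$. Put $\Sigma_N=j_1+\dots+j_N$. Iterating \eqref{eq:inside} and \eqref{eq:lower} gives
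\[
\Sigma_N\le T_1(m,Lm),\qquad 2\Sigma_N+N\le T_2(m,Lm)+C_0 .
\]
Thus $V\le t^{-C_0}z^{\Sigma_N}t^N$. The variable $T_2(m,Lm)$ is tight, so we may truncate $N$ and $\Sigma_N$ before letting $m\to\infty$. Proposition~\ref{prop:m} then gives
\begin{align*}
\limsup_{m\to\infty}Z(m,Lm)&\le C\sum_{N\ge1}t^N\,\sm^{\otimes N}\big[z^{\Sigma_N};\ |S_1+\dots+S_N-\log L|\le C\big]\\
&\le CL^{-\zeta}\sum_{N\ge1}\big(tM_z(\zeta)\big)^N .
\end{align*}
The last series converges, which proves \eqref{eq:ann}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main} for $t=0$]
Write $P(m,n)=\bbP(T_2(m,n)=0)$. Fix a large $L$. By RSW, for small enough $t>0$ and all $m\ge L$,
\[
Z(m,Lm)\le P(m,Lm)+t\le2P(m,Lm).
\]
By \eqref{eq:glue} and Harris, $P(0,n)\le Z(0,n)\le C_Ln^{C/\log L}P(0,n)$. Hence $-\log P(0,n)/\log n$ converges to $\lim_{t\downarrow0}\xi(s,t)$, for every $s$. Taking $s=0$ and using Theorem~\ref{thm:closed}, we see that the limit is $\zeta(\theta_*)$.
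\end{proof}

\section{Half-steps and conformal welding of LQG surfaces}\label{sec:welding}

Throughout this section $\theta\in(\frac14,\frac12)$. Let $\gamma=\sqrt{8/3}$ and $\alpha=\frac2\gamma+\frac\gamma2(1-\theta)$.

\subsection{Quantum disks}

We use the weight-$W$ quantum disk $\cM_2(W)$, and its version $\cM_{2,\bullet}(W)$ with a bulk point sampled from the quantum area. We also use $\cM_{1,2}(\alpha)$, the law of the surface $(\mathbb H,\phi,i,0,x)$ when $(\phi,x)$ is sampled from the Liouville field measure $\mathrm{LF}_{\mathbb H}^{(\alpha,i),(\gamma,0),(\gamma,x)}(d\phi)\,dx$. The definitions are in \cite[Section 3]{NQSZ}. We need the following facts, where $\propto$ means equality up to a positive constant.
\begin{enumerate}
\item[(L1)] The curve $\eta$ of Lemma~\ref{lem:half} is an $\SLE_{8/3}(-\frac23;-\frac43)$, with weight $-\frac43$ on the white side \cite{Zh08}. An independent such curve cuts $\cM_2(2)$ into $\cM_2(\frac43)$ and $\cM_2(\frac23)$, conformally welded along quantum length \cite[Theorem 2.2]{AHS23}.
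\item[(L2)] $\cM_{2,\bullet}(\frac23)$ is proportional to the concatenation of $\cM_2(\frac23)$, $\cM_{2,\bullet}(2)$ and $\cM_2(\frac23)$. Also $\cM_{2,\bullet}(2)\propto\cM_{1,2}(\gamma)$ \cite[Lemmas 3.5 and 3.12]{NQSZ}.
\item[(L3)] The two boundary lengths have density $\propto(\ell_1+\ell_2)^{-\theta}$ under $\cM_{1,2}(\alpha)$ \cite[Lemma 4.3]{NQSZ}. They have density $\propto\sqrt{\ell_1\ell_2}/(\ell_1^{3/2}+\ell_2^{3/2})^2$ under $\cM_2(\frac43)$ \cite[Section 7]{AHS23}. Finally, $\cM_2(\frac23)[e^{-\ell_1-\nu\ell_2}]\propto\varrho(\nu)$ \cite[Lemma 4.8]{NQSZ}.
\item[(L4)] Let $\psi$ map $\mathbb H$ conformally into itself and fix $i$. Let $X_\varepsilon(i)$ be the circle average of the field pulled back by $\psi$. Weight a Liouville field having a $\gamma$-insertion at $i$ by $\varepsilon^{(\alpha^2-\gamma^2)/2}e^{(\alpha-\gamma)X_\varepsilon(i)}$. Outside $\psi(B_\varepsilon(i))$, the result is $|\psi'(i)|^{\lambda}$ times the Liouville field with an $\alpha$-insertion \cite[Section 3.6]{NQSZ}. Here $\alpha(\frac2\gamma+\frac\gamma2-\frac\alpha2)-2=-\zeta(\theta)=\lambda$.
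\end{enumerate}

Normalize $\cM_{1,2}(\alpha)$ so that its length density is $\frac{\theta}{\Gamma(1-\theta)}(\ell_1+\ell_2)^{-\theta}$. Let $\vartheta$ be the harmonic measure of the first boundary arc, seen from the bulk point. For bounded $f$ on $[0,1]$, put
\[
\wh f(r)=\cM_{1,2}(\alpha)\big[f(\vartheta)\,e^{-r\ell_1-\ell_2}\big].
\]
Adding a constant to the field shows that
\begin{equation}\label{eq:scale}
\cM_{1,2}(\alpha)\big[f(\vartheta)\,e^{-\ell_1-\nu\ell_2}\big]=\nu^{\theta-2}\wh f(1/\nu).
\end{equation}

The two boundary points are independent samples from quantum length on $\mathrm{LF}_{\mathbb H}^{(\alpha,i)}$; see \cite[Lemma 3.10 and the proof of Lemma 3.12]{NQSZ}. Given the field and $\ell_1$, the first arc therefore covers each boundary point with probability $\ell_1/(\ell_1+\ell_2)$. By Fubini's theorem this is also the conditional mean of $\vartheta$. Integration gives
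\begin{equation}\label{eq:hats}
\wh 1(r)=g_1(r):=\theta\,\frac{1-r^{\theta-1}}{r-1},\qquad \wh e=g_e .
\end{equation}
As $r\to\infty$, we have $g_1(r)\sim\theta/r$ and $g_e(r)=O(r^{\theta-2})=o(r^{-3/2})$.

\subsection{The half-step via conformal welding}

\begin{proposition}\label{prop:weld}
For bounded measurable $f$, we have $\wh{\cH_0f}=\sH\wh f$.
\end{proposition}

\begin{proof}
In (L1), add a bulk point on the white side of $\eta$ and apply (L2). On one side of the identity we get $\cM_{1,2}(\gamma)$ with an independent curve $\eta$, restricted to the event $\vartheta'>0$. On the other side we get $\cM_2(\frac43)$ welded to the chain formed by $\cM_2(\frac23)$, $\cM_{1,2}(\gamma)$ and $\cM_2(\frac23)$.

Apply the weighting (L4) on both sides, with $\psi$ the map onto the component of the bulk point, and let $\varepsilon\to0$. Both copies of $\cM_{1,2}(\gamma)$ become $\cM_{1,2}(\alpha)$, and the law of $\eta$ is weighted by $\mathsf r^\lambda$.

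Now integrate $f(\vartheta')e^{-r\ell_1-\ell_2}$, where $\ell_1$ is the length of the black arc. If $\ell$ is the length of $\eta$, the weight-$\frac43$ disk contributes
\[
\int_0^\infty\frac{e^{-r\ell_1}\sqrt{\ell_1\ell}}{(\ell_1^{3/2}+\ell^{3/2})^2}\,d\ell_1=\frac23\int_0^\infty e^{-\nu\ell}\frac{\nu^{3/2}}{r^{3/2}+\nu^{3/2}}\,d\nu .
\]
To see this, put $\ell_1=u\ell$ and write $\ell^{-1}e^{-ru\ell}=\int_{ru}^\infty e^{-\nu\ell}d\nu$. Both $\ell$ and $\ell_2$ are sums over the three pieces of the chain. So (L3) and \eqref{eq:scale} give, for some constant $c$,
\begin{equation}\label{eq:stieltjes}
\wh{\cH_0f}(r)=c\int_0^\infty\frac{\nu^{3/2}}{r^{3/2}+\nu^{3/2}}\,\varrho(\nu)^2\,\nu^{\theta-2}\wh f(1/\nu)\,d\nu .
\end{equation}

To find $c$, take $f=1$. Since $\cH_01(\vartheta)\to1$ as $\vartheta\to0$, we have $|1-\cH_01|\le\delta+C_\delta e$ for every $\delta>0$. By \eqref{eq:hats}, the left side of \eqref{eq:stieltjes} is asymptotic to $\theta/r$. The right side is asymptotic to
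\[
\frac{c\theta}r\int_0^\infty\frac{u^{-1/2}}{1+u^{3/2}}\,du=\frac{c\,\theta}{c_0\,r}.
\]
Hence $c=c_0$. Substituting $u=1/\nu$ and using $\varrho(1/u)=\sqrt u\,\varrho(u)$ completes the proof.
\end{proof}

\section{Derivation of the exact formulas}\label{sec:solve}

\subsection{Bounds on the operator}

Let $\frac14<\operatorname{Re}\theta<\frac54$, and put $\mathsf a=\frac78-\frac12\operatorname{Re}\theta\in(\frac14,\frac34)$. We have $\varrho(u)^2\le0.56\,u^{-1/4}$. For $u\le1$ this follows from $1/\varrho(u)\ge1+u/2$, and for $u\ge1$ it follows from $\sqrt u\,\varrho(u)^2\le\frac49$. Consequently,
\begin{equation}\label{eq:contract}
|f(u)|\le u^{-\mathsf a}\quad\Longrightarrow\quad |\sH f(r)|\le\frac{0.56\,\sqrt3}{2\sin(2\pi\mathsf a/3)}\,r^{-\mathsf a}\le0.97\,r^{-\mathsf a}.
\end{equation}

\begin{lemma}\label{lem:series}
The $a_k$ extend meromorphically to the strip, by
\begin{equation}\label{eq:ak}
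a_{k+1}=\frac{c_0f_k(0)}{\frac12-\theta}+c_0\int_0^\infty\big(\varrho(u)^2f_k(u)-f_k(0)\mathbf 1_{u\le1}\big)\,u^{-\theta-1/2}\,du .
\end{equation}
Locally uniformly in $\theta$, we have $|(\theta-\frac12)a_k|\le C\,0.97^k$.
\end{lemma}

\begin{proof}
The singularity of $g$ at $\theta=\frac12$ is removable, and the terms $\theta r^{\theta-1}$ at $r=0$ cancel in $f_0=g-g_e$. Let $\mathsf b=\min(\operatorname{Re}\theta-\frac14,\frac34)$. We claim that
\[
|f_k(r)|\le C\,0.97^k\min(1,r^{-2\mathsf a}),\qquad |f_k(r)-f_k(0)|\le C\,0.97^k\,r^{\mathsf b}.
\]
For $k=0$ this can be read from the formulas, using the maximum principle near $\theta=\frac12$. For larger $k$, start from the bound $|f_k|\le C\,0.97^kr^{-\mathsf a}$ given by \eqref{eq:contract}, and use $\varrho(u)^2\le C/(1+u)$. Bounding the factor $(1+(ru)^{3/2})^{-1}$ by $1$ gives the uniform bound. Bounding it by $(ru)^{-2\mathsf a}$ then gives the decay. Finally,
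\[
|f_{k+1}(r)-f_{k+1}(0)|\le C\,0.97^k\int_0^\infty\frac{u^{-3/4}}{1+u}\min\{1,(ru)^{3/2}\}\,du\le C\,0.97^k\,r^{3/4}.
\]

For real $\theta<\frac12$, dominated convergence gives $a_{k+1}=c_0\int\varrho^2u^{-\theta-1/2}f_k\,du$, which is \eqref{eq:ak}. Since $\mathsf b>\operatorname{Re}\theta-\frac12$, the integral in \eqref{eq:ak} is analytic in the whole strip and satisfies the stated bound.
\end{proof}

To evaluate $\sH$ on explicit functions, write $x=r^{3/2}$ and $y=\nu^{3/2}$. By \eqref{eq:stieltjes},
\begin{equation}\label{eq:xy}
\sH f(r)=\frac{\sqrt3}{2\pi}\int_0^\infty\frac{\nu^{\theta-1}\varrho(\nu)^2f(1/\nu)}{x+y}\,dy .
\end{equation}
Let $P$ be real on $(0,\infty)$, analytic in $|\arg r|<\frac{2\pi}3$, and continuous up to the two boundary rays. Suppose that $P$ is $O(1/|r|)$ at $0$ and decays like a power at infinity. Cauchy's formula in the variable $x$ shows that $P=\sH f$ as soon as
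\begin{equation}\label{eq:jump}
-\tfrac2{\sqrt3}\operatorname{Im}P(e^{2\pi i/3}\nu)=\nu^{\theta-1}\varrho(\nu)^2f(1/\nu)\qquad\text{for all }\nu>0 .
\end{equation}

\subsection{Expression of the renewal measure via the operator}

Let $\theta\in(\frac14,\frac12)$, so that $q>1$. Set $h=\cH1$ and $G=(h-1)/(q^{-1}-1)$. By \eqref{eq:ends},
\begin{equation}\label{eq:G}
G(0)=0,\qquad G(1)=1,\qquad \cH G=1-G,\qquad \cH(1-G)=G/q .
\end{equation}

\begin{lemma}\label{lem:g}
We have $g+\sH g=g_1$ and $\wh G=g$.
\end{lemma}

\begin{proof}
Consider
\[
P=g_1-g=\frac\theta{(1-q)(1+x)}\Big(\frac{1+q+(1-q)x-2xr^{\theta-1}}{r-1}+p\Big).
\]
The inner numerator vanishes at $r=1$. The large bracket vanishes at $r=e^{\pm2\pi i/3}$, by the definitions of $p$ and $q$. So $P$ has the regularity required for \eqref{eq:jump}. Using
\[
\frac1{e^{2\pi i/3}\nu-1}=\frac{(e^{-2\pi i/3}\nu-1)(1-\nu)}{1-y^2},
\]
one finds that both sides of \eqref{eq:jump}, with $f=g$, equal
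\[
\frac{\theta(1-\nu)}{(1-q)(1-y)^2(1+y)}\Big(\nu\big(1+q-(1-q)y\big)-y\nu^{\theta-1}\big(2q\nu+p(1-\nu)\big)\Big).
\]
Hence $g+\sH g=g_1$.

Since $G(0)=0$, we have $\cH_0G=\cH G=1-G$. Proposition~\ref{prop:weld} gives $\wh G+\sH\wh G=g_1$. Both $g$ and $\wh G$ are $O(r^{-\mathsf a})$, so they agree by \eqref{eq:contract}.
\end{proof}

By \eqref{eq:G},
\[
F_{2m}=q^{-m}G-\cH^{2m}(G-e),\qquad F_{2m-1}=q^{-m}G+\cH^{2m-1}(G-e).
\]
The function $G-e$ vanishes at $0$ and $1$. By \eqref{eq:ends}, so do all its iterates, and thus $\cH$ acts on them as $\cH_0$. Since $r^{3/2}g(r)\to g_*$, the limits $C_k=\lim_{r\to\infty}r^{3/2}\wh F_k(r)$ exist, and
\begin{equation}\label{eq:Ck}
C_{2m}=q^{-m}g_*-a_{2m},\qquad C_{2m-1}=q^{-m}g_*+a_{2m-1}.
\end{equation}
Proposition~\ref{prop:ratio} implies that $|F_k-(U_k/U_1)F_1|\le\delta F_1+C_\delta e$ for every $\delta>0$. As $g_e=o(r^{-3/2})$, we get $C_k=(U_k/U_1)C_1$. We will see in \eqref{eq:C1} that $C_1>0$. Multiplying \eqref{eq:conv} by $z^{m-1}$ and summing over $m$ therefore gives
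\begin{equation}\label{eq:MK}
M_z(\zeta(\theta))=\frac{\sum_{m\ge1}z^{m-1}C_{2m}}{\sum_{m\ge1}z^{m-1}C_{2m-1}}=K_z(\theta),\qquad \theta\in(\tfrac14,\tfrac12).
\end{equation}

\subsection{The case $z=0$}

We keep $\theta\in(\frac14,\frac12)$ and compute $K_0=C_2/C_1$. For real $a$ with $a'=2a/3\notin\mathbb Z$, let
\[
P_a(r)=\frac{\sqrt3}2\Big(\frac{\cot\pi a'-r^a/\sin\pi a'}{(1+x)^2}-\frac{a'\cot\pi a'}{1+x}\Big).
\]
For $P=P_a$, the left side of \eqref{eq:jump} is $\nu^a/(1-y)^2$. In a combination $\sum n_aP_a$ with $\sum n_a=\sum an_a=0$, the poles at $x=-1$ cancel. It follows that
\[
\sH g_e=(1-\theta)P_1+\theta P_2-P_{\theta+1},\qquad \sH g_1=\theta\,(P_\theta-P_{\theta+1}-P_1+P_2).
\]
Put $\chi=\cot(\varphi+\frac{2\pi}3)$. The coefficients of $r^{-3/2}$ at infinity in these two functions are
\[
d_e=\frac13-\theta+\frac{(\theta+1)\chi}{\sqrt3},\qquad d_1=-\frac\theta{\sqrt3}\big(\theta\cot\varphi-(\theta+1)\chi+\sqrt3\big).
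\]
The corresponding coefficient in $\wh h=g_1+(q^{-1}-1)g$ is $-\theta p/q$. We have $F_1=h-\cH_0e$ and $F_2=h-\cH_01+\cH_0^2e$. With $\tau=\tan\varphi$ and $\mathsf N=\frac{1+\tau^2}{\sqrt3(\sqrt3-\tau)}>0$, this gives
\begin{equation}\label{eq:C1}
C_1=-\frac{\theta p}q-d_e=\mathsf N\,\cD(\theta),\qquad C_2=-\frac{\theta p}q-d_1+d_2=\mathsf N\,\theta\Big(1+\frac{\sqrt3\,\theta}\tau\Big)+d_2,
\end{equation}
where $d_2=\lim r^{3/2}\sH^2g_e(r)$.

By \eqref{eq:xy}, $d_2=\frac{\sqrt3}{2\pi}\int\nu^{\theta-1}\varrho(\nu)^2(\sH g_e)(1/\nu)\,dy$. Setting $E=\theta-\frac12-\frac{\sqrt3}2\chi+d_e$, the integrand is
\[
\frac{(1-\nu)^2}{(1-y^2)^2}\Big(\theta\nu^\theta+(\theta-1)\nu^{\theta+1}+E\nu^{\theta+2}+d_e\nu^{\theta+1/2}+\frac{\sqrt3\,\nu}{2\sin(\varphi+2\pi/3)}\Big).
\]
We integrate term by term, taking Hadamard finite parts at $y=1$ and using
\[
\frac{\sqrt3}{2\pi}\,\mathrm{f.p.}\!\int_0^\infty\frac{\nu^a\,dy}{(1-y^2)^2}=\frac{k(a)}{4\sqrt3},\qquad k(a)=\Big(a-\frac32\Big)\tan\frac{\pi a}3 .
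\]
With $\Delta(a)=k(a)-2k(a+1)+k(a+2)$, we obtain
\[
4\sqrt3\,d_2=\theta\Delta(\theta)+(\theta-1)\Delta(\theta+1)+E\Delta(\theta+2)+d_e\Delta(\theta+\tfrac12)+\frac3{4\sin(\varphi+2\pi/3)} .
\]
The tangents that occur are $\tan\frac{\pi(\theta+i)}3$ for $i=0,1,2$ and their negative reciprocals. Apply $\tan(u/2)=\csc u-\cot u$ and $\cot(u/2)=\csc u+\cot u$, and collect powers of $\theta$. The result is
\[
d_2=\frac{\mathsf N}{\tau(\tau^2-3)}\Big(4\sqrt3\,\theta^2+8\theta\tau-\frac{\sqrt3}{24}(27-5\tau^2)-\frac{9\sqrt3}8(3\tau^2-1)\cos\varphi\Big).
\]
Since $\tau(\tau^2-3)\cos^3\varphi=-\sin3\varphi$ and $(1-3\tau^2)\cos^3\varphi=\cos3\varphi$, substitution in \eqref{eq:C1} yields
\[
\frac{C_1-C_2}{\mathsf N}=\frac{\sqrt3\cos\varphi}{\sin3\varphi}\Big(\cD(\theta)^2-\frac98(1-\cos3\varphi)\Big).
\]
As $3\varphi=2\pi\theta$, the ratio $C_2/C_1$ is the left side of \eqref{eq:closed}.

\subsection{Proof of Theorem~\ref{thm:moment} by analytic continuation}

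The singularities of $K_0$ at $\theta=\frac12$ and $\theta=1$ are removable. So its first pole in $(\frac14,\frac54)$ is $\theta_*$.

By Landau's theorem, the Laplace transform of a positive measure is singular at its abscissa of convergence. Together with \eqref{eq:MK}, this shows that $M_0(\zeta(\theta))=K_0(\theta)$ for $\theta<\theta_*$, and that $M_0$ is infinite beyond $\xi$.

Since $M_z\ge M_0$, the abscissa of $M_z$ is $\zeta(\theta_z)$ for some $\theta_z\in[\frac12,\theta_*]$. By Lemma~\ref{lem:series}, $K_z$ is meromorphic in the strip. It agrees with $M_z\circ\zeta$ below $\theta_z$, and it has a pole at $\theta_z$ by Landau's theorem. Finally $\theta_z\ne\frac12$, because $K_z\le1$ on $(\frac14,\frac12)$. \qed

\section{Proof of Theorem~\ref{thm:ld}}

\begin{lemma}\label{lem:slope}
As $\beta\downarrow0$, we have $\xi(1,e^{-\beta})=\mu\beta+o(\beta)$.
\end{lemma}

\begin{proof}
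As $\theta\to\frac12$, we have $q-1\sim\frac{2\pi}{\sqrt3}(\frac12-\theta)$ and $g_*\sim1/(q-1)$. By \eqref{eq:ak}, $a_{k+1}/g_*\to\frac32f_k(0)$. Hence, as $(\theta,z)\to(\frac12,1)$,
\begin{equation}\label{eq:near}
K_z(\theta)=1-(q-z)\Big(\frac32\sum_{k\ge0}f_k(0)+o(1)\Big),
\end{equation}
where the sum is evaluated at $\theta=\frac12$. We now compute it.

At $\theta=\frac12$, with $w=\sqrt r$,
\[
g_1=\frac1{2w(1+w)},\qquad g_e=\frac1{2w(1+w)^2},\qquad g=\frac1{2w}-\frac23+o(1)\quad(r\to0).
\]
Thus $f_0(0)=\frac13$ and $\sH g(0)=(g_1-g)(0)=\frac16$.

The operator $\sH$ is symmetric for the pairing $\langle f,\tilde f\rangle=c_0\int\varrho^2u^{1/2}f\tilde f\,du$, and $\sH f(0)=\langle1,f\rangle$. Let $\Psi=1+2g_1=1/(w\varrho)$. The criterion \eqref{eq:jump} gives $\sH\Psi=2g_1$, since both of its sides equal $\nu^{-1/2}\varrho(\nu)$. Therefore $\Psi-\sH\Psi=1$, and
\begin{equation}\label{eq:telescope}
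\sH f(0)=\langle\Psi,f\rangle-\langle\Psi,\sH f\rangle .
\end{equation}
Applied to $f_k$, this telescopes to $\sum_{k\ge1}f_k(0)=\langle\Psi,g-g_e\rangle$. All the integrals converge by the bounds in the proof of Lemma~\ref{lem:series}.

Direct integration gives
\[
\langle\Psi,g_1\rangle=c_0\int_0^\infty\frac{dw}{1+w+w^2}=\frac12,\qquad \langle\Psi,g_e\rangle=c_0\int_0^\infty\frac{dw}{(1+w)(1+w+w^2)}=\frac14 .
\]
Now $\langle\Psi,g\rangle+\langle\Psi,\sH g\rangle=\frac12$ by Lemma~\ref{lem:g}, while $\langle\Psi,g\rangle-\langle\Psi,\sH g\rangle=\frac16$ by \eqref{eq:telescope}. So $\langle\Psi,g\rangle=\frac13$, and
\[
\frac32\sum_{k\ge0}f_k(0)=\frac32\Big(\frac13+\frac13-\frac14\Big)=\frac58 .
\]

Take $t=e^{-\beta}$ and $z=e^{-2\beta}$ in \eqref{eq:near}. The equation $tK_z=1$ gives $z-q\sim\frac85\beta$, that is, $1-q\sim\frac{18}5\beta$. Since $1-q\sim2\sqrt3\pi\,\zeta(\theta)$, we get $\zeta(\theta)\sim\frac{18}5\cdot\frac{\beta}{2\sqrt3\pi}=\mu\beta$.
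\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ld}]
Fix a large integer $L$. The variables $V_i=T_2(L^i,L^{i+1})$ are independent and have uniformly exponential tails. Let $b_N=\sum_{1\le i<N}\bbE V_i$. By \eqref{eq:glue}, the inequality $e^{-u}\le1-u+u^2$ for $u\geq0$, and Jensen's inequality,
\[
e^{-\beta(b_N+CN+C_L)}\le\bbE e^{-\beta T_2(L^N)}\le e^{-\beta b_N+C_L\beta^2N},
\]
where $C$ does not depend on $L$. Let $N\to\infty$ and then $\beta\to0$. By Lemma~\ref{lem:slope}, all limit points of $b_N/N$ lie in $[\mu\log L-C,\mu\log L]$.

The strong law of large numbers applies to the $V_i$, and to the independent variables $Y(L^i)$. By \eqref{eq:glue} and monotonicity in $n$, almost surely all limit points of $T_2(n)/\log n$ are within $C/\log L$ of $\mu$. Letting $L\to\infty$ proves the first claim. The limit of the ratio follows from \cite{Yao}.

For $\beta>0$, the number $\xi(1,e^{-\beta})$ solves $\sm[e^{\zeta S-\beta(2j+1)}]=1$. The set of $(\zeta,\beta)$ where the left side is finite is convex. It contains $(0,0)$ and, by Theorem~\ref{thm:moment}, points with the same $\beta$ and slightly larger $\zeta$. By monotonicity, the solution is an interior point of this set. The implicit function theorem shows that $\beta\mapsto\xi(1,e^{-\beta})$ is smooth on $(0,\infty)$.

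This function is also concave, has slope $\mu$ at $0$, and increases to $\xi$. So its derivative takes every value in $(0,\mu)$. The G\"artner--Ellis theorem \cite{DZ} gives the claim for $0<\rho<\mu$. The case $\rho\ge\mu$ follows by monotonicity in $\rho$, and the case $\rho=0$ is Theorem~\ref{thm:main} with $t=0$.
\end{proof}

\appendix
\section{Percolation near a rough boundary point}

\subsection{Crossing estimates}

Fix a state $(D,I)$ and a site $x\in I$. Normalize $\psi_D$ so that a point on the arc of $x$ is sent to $1$. For a large constant $b$, let $\Lambda_k=\psi_D^{-1}\{u:|u-1|\le2b^{-k}\}$. Let $l$ be the largest index with $I\subset\Lambda_l$, so that $\omega_D(I)\asymp b^{-l}$. A curve is black if it is covered by black hexagons.
\begin{enumerate}
\item[(C1)] A conformal rectangle of extremal length at most $M$ has a black crossing with probability at least $c(M)$.
\item[(C2)] For $1\le k<h\le l$, every curve in $D$ from $\Lambda_h$ to the complement of $\Lambda_k$ has diameter at least $10$. A monochromatic such curve exists with probability at most $C2^{k-h}$.
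\end{enumerate}
These are standard consequences of RSW. In a rectangle of extremal length $M$ whose shortest transversal has length $\ell$, every crossing meets that transversal and has diameter at least $(\sqrt M-2)\ell$; see \cite[Section 2.2]{KS17}. For large $M$, it therefore crosses a fixed Euclidean annulus of large ratio. By duality this gives (C1) for small $M$. For general $M$, glue short crossings at the two ends to crossings in the bulk, where Koebe's theorem applies.

In (C2), a transversal separates a whole boundary edge from $0$, so $\ell\ge c$. For large $b$, crossing one level then requires diameter at least $10$ and has probability at most $1/4$. Alternate levels are independent, which gives (C2).

\begin{proof}[Proof of Lemma~\ref{lem:w}]
Sample $\mathsf z$ from $\omega_D$ and $\mathsf u$ uniformly from $[\frac14,\frac12]$, independently of the colors. Let $\mathsf y$ be the first boundary site, counterclockwise from $\mathsf z$, with $\mathsf y\leftrightarrow\psi_D^{-1}(\mathsf u\mathbb D)$. Set $w_D(y)=\bbP(\mathsf y=y)$.

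By Lemma~\ref{lem:half}, $\bbP(I\leftrightarrow\psi_D^{-1}(\mathsf u\mathbb D))=\mathsf f(\omega_D(I))+o(1)$ uniformly in $I$, for a continuous function $\mathsf f$ with $\mathsf f(1)>0$. Parametrize the boundary by $\mathbb R/\mathbb Z$ using harmonic measure, and write $I=[a,a']$. Given $\mathsf z$, the probability that $\mathsf y\in I$ is
\[
\mathsf f(a'-\mathsf z)-\mathsf f(a-\mathsf z)+\mathsf f(1)\mathbf 1_{\mathsf z\in I}+o(1),
\]
with differences taken in $[0,1)$. Averaging over $\mathsf z$ proves (a), with $c_*=\mathsf f(1)$.

For (b) we may assume that $l$ is large. Put $k=\lfloor l/2\rfloor$. The event $\mathsf y\in I$ implies $I\leftrightarrow O_D$. Also $\bbP(\mathsf z\in\Lambda_k)\le Cb^{-k}$. If $\mathsf z\notin\Lambda_k$ and $\mathsf y\in I$, then no black crosscut separates $\Lambda_{l-1}$ from the complement of $\Lambda_{k+1}$, since one end of such a crosscut would give an earlier connected site. So there is a white crossing between these levels. The Harris inequality and (C2) give $w_D(I)\le C2^{-k}\bbP(I\leftrightarrow O_D)$.
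\end{proof}

\subsection{Proof of Proposition~\ref{prop:ratio}}

Recall that $\cK$ is the black cluster of $I$. Let $E_k=\{\cK\not\subset\Lambda_k\}$, which is the sure event for $k>l$. Let $\pi_h$ be the probability of a black curve from $\Lambda_h$ to the complement of $\Lambda_2$. Gluing with (C1) and the Harris inequality gives
\begin{equation}\label{eq:qm}
\bbP(E_k)\le C^k\,\bbP(E_1),\qquad \bbP(E_{h+1})\,\pi_{h-1}\le C\,\bbP(E_1)\quad(4\le h\le l).
\end{equation}

\medskip\noindent\textbf{Step 1. Small clusters are negligible.} We claim that for $i\ge1$ and $4\le k\le l$,
\begin{equation}\label{eq:early}
\bbP(\cG(D,I)\setminus E_k)+\bbE\big[w_{D^i}(J^i);\,E_k^c\big]\le C2^{-ck}\,\bbP(E_1).
\end{equation}
Condition on $\cK$, on the event $E_{h+1}\setminus E_h$ with $k\le h\le l$. By (C2), all sites within two steps of $\cK$ lie in $\Lambda_{h-1}$.

For $i=1$, apply Lemma~\ref{lem:w}(b) in $D^1$. We have $\omega_{D^1}(J^1)\le Cb^{-h}$, and $O_{D^1}\subset O_D$ by the Schwarz lemma. Hence $w_{D^1}(J^1)\le C2^{-ch}\pi_{h-1}$.

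If $\cG(D,I)$ holds, or if $J^i\neq\emptyset$ for some $i\ge2$, then $J^2\neq\emptyset$. Indeed, otherwise $d^*$ takes no integer value in $D^2\cup\partial D^2$. So the white circuit $\partial D^2$ contains a neighbor of $\cK$. This circuit surrounds $0$. It therefore contains two disjoint white paths that avoid $\cK$ and its neighbors and run from $\Lambda_{h-1}$ to the complement of $\Lambda_2$. By BK and (C2), the conditional probability of this is at most $\pi_{h-1}^2\le C2^{-h}\pi_{h-1}$.

Summing over $h$ and using \eqref{eq:qm} proves \eqref{eq:early}.

If $I$ is connected to a black circuit around $0$, then $\cG(D,I)$ holds. By (C1), this has probability at least $c\,\bbP(E_1)$. Combining this with \eqref{eq:qm} and \eqref{eq:early}, we obtain
\begin{equation}\label{eq:phi}
c\,\bbP(E_1)\le\Phi(D,I)\le C\,\bbP(E_1),
\end{equation}
and the boundedness of $R_i$ for $i\ge1$. When $l<4$, both statements follow from $\bbP(E_1)\ge c$. Lemma~\ref{lem:w}(b) gives $R_0(D,x)\le C\omega_D(x)^c$, which tends to $0$ by the Beurling estimate.

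To bound $R_1$ from below, require that $I$ is connected to a black circuit in $\{|\psi_D|>\frac12\}$, and that there is a white circuit in $\{\frac18<|\psi_D|<\frac14\}$. Then $J^1=\partial D^1$ and $\CR(D^1)\ge c\,\CR(D)$. So $R_1\ge c$ when $\CR(D)$ is large.

\medskip\noindent\textbf{Step 2. Coupling.} Let $I$ and $I'$ be arcs containing $x$ and contained in $\Lambda_h$, with $h$ much larger than $k$. Let $\sigma$ be an unconditioned configuration. Let $\sigma_I$ and $\sigma_{I'}$ be conditioned on the event $E_k$ for $I$ and for $I'$, respectively.

Reveal the three configurations site by site. Start with the sites meeting $\Lambda_h$ and their neighbors, and then reveal the neighbors of each newly found white site of $\sigma$. By the Harris inequality, we can couple them so that every revealed black site of $\sigma$ is black in the other two. By (C2), with probability at least $1-C2^{k-h}$ the procedure stops inside $\Lambda_{k+1}$, at a crosscut that is black in all three configurations.

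Beyond this crosscut, $\sigma_I$ and $\sigma_{I'}$ have the same conditional law: percolation conditioned on the crosscut being connected to the complement of $\Lambda_k$. We take them equal there. In both, $d^*$ vanishes on the crosscut. Hence $d^*(0)$ and all the pairs $(D^i,J^i)$, $i\ge1$, agree. Together with \eqref{eq:qm}--\eqref{eq:phi}, this gives
\begin{equation}\label{eq:cauchy}
|R_i(D,I)-R_i(D,I')|\le C2^{-ck}+C(k)\,2^{-h}.
\end{equation}

\medskip\noindent\textbf{Step 3. Conclusion.} Let $\CR(D)\to\infty$ and $\omega_D(I)\to\vartheta>0$. By Lemmas~\ref{lem:half} and~\ref{lem:w}(a), $W_i(D,I)/\CR(D)^\lambda\to c_*F_i(\vartheta)$.

With probability at least $c$, the boundary $\partial D^{2m}$ is connected to a black circuit around $0$. In that case $d^*$ is constant modulo $1$ inside the circuit, and all later sets $J^{2m'}$ are empty or full. Thus
\[
\Phi(D,I)=\bbE\big[\omega_{D^{2m}}(J^{2m})\big]+O((1-c)^m)+o(1).
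\]
So $\Phi(D,I)$ converges to a limit $\Phi_\infty(\vartheta)$, which is positive by \eqref{eq:phi}.

Now take $I'=\{x\}$ in \eqref{eq:cauchy}. Choosing $k$ large and then $h$ large, we see that for each $\delta>0$ and all small enough $\vartheta$,
\[
\limsup_{\CR(D)\to\infty}\ \sup_{x\in\partial D}\Big|R_i(D,x)-\frac{c_*F_i(\vartheta)}{\Phi_\infty(\vartheta)}\Big|\le\delta .
\]
Therefore $c_*F_i(\vartheta)/\Phi_\infty(\vartheta)$ has a limit $U_i$ as $\vartheta\downarrow0$, and $R_i(D,x)\to U_i$ uniformly. \qed

\end{document}
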